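\documentclass[reqno,12pt]{amsart}
\usepackage{geometry,amsmath,amssymb}
\newtheorem{The}{Theorem}[section]
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\T{\mathbb T}
\def\bP{\mathbf P}\def\cT{\mathcal T}\def\cP{\mathcal P}
\def\cG{\mathcal G}\def\cA{\mathcal A}\def\cD{\mathcal D}
\def\Mane{\widetilde{\mathcal N}}\def\vep{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jet}{Jet}
\DeclareMathOperator{\Ev}{Ev}

\begin{document}
\title[Analytic genericity of zero entropy]{Analytic genericity of zero entropy for Ma\~n\'e sets of Tonelli Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

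\begin{abstract}
The action-minimizing orbits of a Tonelli Lagrangian can be chaotic, but this is expected to be exceptional. We prove that, after a generic real-analytic potential is added to a real-analytic Tonelli Lagrangian, the Ma\~n\'e sets of all cohomology classes have zero topological entropy. The result holds in every dimension, for autonomous and time-periodic systems, and for all members of a finite-dimensional family at once. The complex domain of the potentials is fixed, and genericity holds in the sense of both category and measure.
\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a closed connected real-analytic manifold of dimension $d$, and let $\T=\R/\Z$. We treat two kinds of systems together. In the \emph{autonomous case} we put $Q=M$ and $\cT=TM$. In the \emph{periodic case} we put $Q=M\times\T$ and $\cT=TM\times\T$. The projection $\cT\to Q$ is denoted by $\pi$, and a \emph{potential} is a function on $Q$. A Lagrangian $L:\cT\to\R$ is \emph{Tonelli} if it is superlinear in the fibers, has positive definite fiberwise Hessian, and the equation
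$$\frac{d}{dt}\frac{\partial L}{\partial v}=\frac{\partial L}{\partial x}$$
defines a complete flow $\phi_t$ on $\cT$.

This paper concerns the complexity of the minimizing orbits of this flow. Mather theory \cite{Ma91} attaches to each $c\in H^1(M,\R)$ the $c$-minimal measures and three compact invariant sets. These are the Mather set, the Aubry set and the Ma\~n\'e set $\Mane(c)$, the last being the largest. Their dynamics is not restricted in general. For any vector field $Y$ on $M$, the Ma\~n\'e set of $\frac12|v-Y(x)|^2$ at $c=0$ contains a copy of the flow of $Y$.

Ma\~n\'e \cite{Mane96} proposed to study these objects after adding a generic potential. He proved generic uniqueness of the minimal measure of a given class, and conjectured that this measure is generically periodic. Bernard and Contreras \cite{BC08} proved that generically every class has finitely many ergodic minimal measures. Neither theorem limits the dynamics of an individual measure. Progress on the conjecture has been made in topologies of low regularity: see \cite{FR15}, the results on surfaces in \cite{CFR15,Co24}, and the recent preprints \cite{P1,P2} on the $C^2$ topology.

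Periodicity cannot hold for all classes, because irrational rotation vectors must occur. Zero entropy is a weaker conclusion which could hold for all of them. In ergodic optimization it is the weak form of the conjecture on typical optimizing measures \cite{Bo18}. There it was proved for generic H\"older functions by Morris \cite{Mo08}, before Contreras \cite{Co16} obtained periodicity; see \cite{HKL26} for prevalence. Analytic functions have been treated over analytic expanding circle maps \cite{GS24,GSZ25}, by arguments which are partly one-dimensional. All these results assume uniform hyperbolicity, which is not available for a general Lagrangian.

As far as we know, generic zero entropy has been open in the analytic topology even for a single class, except in the low dimensions where it is automatic. The difficulty is that an analytic potential cannot be localized near one orbit. We solve this problem in all dimensions and for all classes simultaneously.

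We first describe the spaces of potentials. Fix an analytic embedding of $Q$ into the open unit ball of some $\R^D$. Polynomials on $\R^D$ are then potentials.

\begin{Def}
A real Banach space $E$ of analytic functions on $Q$ is \emph{admissible} if it embeds continuously in $C^1(Q)$, contains the polynomials, and satisfies $\|x^\alpha\|_E\le C_E^{|\alpha|+1}$ for some $C_E\ge1$ and all $\alpha\in\N^D$.
\end{Def}

The standard examples are the following.
\begin{enumerate}
\item[(i)] If $Q$ is a torus, embedded by sines and cosines, take the functions with a bounded holomorphic extension to a strip of any given width.
\item[(ii)] In general, take the functions with a bounded holomorphic extension to a given complex neighborhood of $Q$ to which the embedding extends boundedly.
\end{enumerate}
A Borel set $\cG\subset E$ is \emph{prevalent} \cite{HSY92} if some compactly supported probability measure on $E$ gives full measure to every translate of $\cG$.

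\subsection{Setup and main result}
Let $(L_\sigma)_{\sigma\in\R^p}$ be a family of Lagrangians on $\cT$. The value $p=0$, a single Lagrangian, is allowed. We assume:
\begin{enumerate}
\item[\bf(H1)] \textbf{Analyticity}: the function $(\sigma,\zeta)\mapsto L_\sigma(\zeta)$ is real-analytic.
\item[\bf(H2)] \textbf{Tonelli condition}: $L_\sigma-V$ is Tonelli for all $\sigma$ and all analytic potentials $V$.
\end{enumerate}
In the autonomous case, (H2) only says that each $L_\sigma$ is Tonelli. The kinetic energy of an analytic Riemannian metric is an example in both cases.

\begin{The}\label{main}
Assume \textup{(H1)--(H2)} and let $E$ be admissible. There is a dense and prevalent $G_\delta$ set $\cG\subset E$ with the following property. For all $V\in\cG$, $\sigma\in\R^p$ and $c\in H^1(M,\R)$, the flow of $L_\sigma-V$ has zero topological entropy on its Ma\~n\'e set $\Mane(c)$.
\end{The}

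The measure behind the prevalence statement is explicit. Let $\bP$ be the product of the uniform probabilities on $[-1,1]^{\N^D}$. For $0<\rho<1$ put
\begin{equation}\label{series}
V_a(x)=\sum_{\alpha\in\N^D}a_\alpha\rho^{|\alpha|}x^\alpha .
\end{equation}

\begin{The}\label{main2}
Assume \textup{(H1)--(H2)}. Let $V_*$ be an analytic potential and $0<\rho<1$. Then the conclusion of Theorem \ref{main} holds for $V=V_*+V_a$, for $\bP$-almost every $a$.
\end{The}

\begin{Cor}\label{cor}
Let $M=\T^d$ and let $E$ be admissible.
\begin{enumerate}
\item Let $H_0:\R^d\to\R$ be analytic and superlinear, with positive definite Hessian. For generic $V\in E$ and every $\vep>0$, all Ma\~n\'e sets of the Hamiltonian $H_0+\vep V$ have zero topological entropy.
\item Let $Q=\T^d$ and let $\mathbf g$ be an analytic Riemannian metric. For generic $V\in E$ with $\max V<1$, the geodesic flow of $(1-V)\mathbf g$ has zero topological entropy on the set of geodesics whose lifts to $\R^d$ are globally minimizing.
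\end{enumerate}
\end{Cor}

\begin{Rem}
No smallness or hyperbolicity is assumed. Genericity cannot be omitted in Theorem \ref{main}, as is shown by the example above with an analytic $Y$ of positive entropy. We make no claim about periodicity of the minimal measures.
\end{Rem}

\subsection{Outline of this paper}
A minimal measure of positive entropy has exponentially many orbit segments of length $T$. Several of them therefore have the same homology and exponentially close endpoints, so their actions are exponentially close. This is unlikely if the actions can be changed independently by the potential. An analytic perturbation of degree $k$ can only have size $e^{-Ck}$. So we need polynomials of degree $o(T)$ which distinguish one of these segments from the others.

The other segments cross a transverse section at about $T$ points. One factor for each point gives degree of order $T$, which is too large. The main new step is to show that positive entropy makes the measure two-dimensional on a suitable section, in a weak sense. This allows one factor of degree $O((5/2)^\ell)$ to vanish at $3^\ell$ of the points.

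Section \ref{prelim} recalls Mather theory and introduces the sections. Section \ref{geom} proves the two-dimensionality. Section \ref{poly} constructs the polynomials. Section \ref{proofs} estimates the measure of the exceptional potentials and proves the theorems. The facts needed from smooth ergodic theory are in Appendix \ref{app}.

\section{Preliminaries: Mather theory}\label{prelim}
Let $L$ be a Tonelli Lagrangian. Let $\widetilde M$ be the covering of $M$ with deck group $H_1(M,\Z)/\text{torsion}$. Its volume growth is polynomial. A curve $\gamma:[t_0,t_1]\to\widetilde M$ is a \emph{minimizer} if it has least action among the absolutely continuous curves on $[t_0,t_1]$ with the same endpoints. An invariant probability measure is \emph{$c$-minimal} if it minimizes $\int(L-\eta_c)\,d\mu$ among such measures, where $\eta_c$ is a closed one-form of class $c$. We use the following results; see \cite{Ma91} and, for (1), \cite{Be02}.

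\begin{Pro}\label{mather}
\begin{enumerate}
\item The set $\Mane(c)$ is compact and invariant, and every invariant probability measure on it is $c$-minimal.
\item \textup{(Graph property)} If $\mu$ is $c$-minimal, then $\supp\mu$ is compact, and $\pi$ is injective on $\supp\mu$ with Lipschitz inverse.
\item Orbit segments in the support of a $c$-minimal measure lift to minimizers in $\widetilde M$. Conversely, a compactly supported ergodic measure with this property is $c$-minimal for some $c$.
\end{enumerate}
\end{Pro}

Until the end of Section \ref{poly}, $L$ is analytic and $\mu$ is an ergodic $c$-minimal measure of entropy $h>0$. Put $K=\pi(\supp\mu)\subset\R^D$, and write $\hat x\in\supp\mu$ for the point above $x\in K$. We also regard $\mu$ and $\phi_t$ as living on $K$. Let $\hat X$ be the generator of the flow on $\cT$. Then $X(x)=D\pi\,\hat X(\hat x)$ is a Lipschitz vector field on $K$ which generates the flow on $K$.

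Since $h>0$, there is $x_0\in K$ with $X(x_0)\ne0$. Let $g$ be an affine function on $\R^D$ with $g(x_0)=0$, $|\nabla g|=1$ and $\nabla g\cdot X(x_0)>0$. For small $r_0$ we call
$$\Sigma=K\cap\{g=0\}\cap\bar B(x_0,r_0)$$
a \emph{section}. Parametrize the orbit of $z\in\Sigma$ near $z$ by $s=g$. Denote it by $\gamma_z(s)$, and put $w_z(s)=dt/ds$. The flow is analytic. So, for small $s_0$, the functions $\gamma_z$ and $w_z$ are holomorphic on $|s|\le2s_0$ with bounds independent of $z$, and $\gamma_z$ takes values in the unit polydisc. For real $s$, $w_z(s)$ is bounded below by a positive constant.

By the graph property, the \emph{strands} $\gamma_z([-s_0,s_0])$, $z\in\Sigma$, are disjoint. Their union $U$ is a neighborhood of $x_0$ in $K$. Fix $r_1>0$ with $K\cap B(x_0,2r_1)\subset U$ and put $\Sigma'=\Sigma\cap B(x_0,r_1)$. On $U$ we have
$$d\mu=d\nu(z)\,w_z(s)\,ds$$
for a finite measure $\nu$ on $\Sigma$, and $\nu(\Sigma')>0$.

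The \emph{crossings} of an orbit segment in $K$ are its points in $\Sigma$, counted with multiplicity. A segment of duration $T\ge1$ has $O(T)$ crossings. If its endpoints are outside $U$, it meets $U$ exactly in the strands through its crossings.

\section{Transverse geometry of minimal measures}\label{geom}
\begin{Def}
A triangle $z,y,y'$ in $\R^D$ of diameter $r>0$ is \emph{fat} if $|(y-z)\wedge(y'-z)|\ge r^{9/4}$. All its heights are then at least $r^{5/4}$. A compact set is \emph{flat} if it does not contain the vertices of arbitrarily small fat triangles.
\end{Def}

\begin{The}\label{nonflat}
One can choose $x_0$ and $g$ so that, for all small $r_0$, every flat compact subset of $\Sigma$ has zero $\nu$-measure.
\end{The}

The proof shows that flatness on all sections would keep nearby orbits in linear order for a long time. An unstable neighbor would then be trapped between two orbits which stay close.

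We begin by linearizing the flow. Fix $z\in\Sigma$. For $y\in\Sigma$ near $z$ put $\xi_y=\exp_{\hat z}^{-1}\hat y$, so that $|\xi_y|$ is comparable to $|y-z|$. Let
$$J_t=D\pi\circ D\phi_t(\hat z):T_{\hat z}\cT\to\R^D,$$
and let $j_t$ be $J_t$ followed by the orthogonal projection onto $X(\phi_tz)^\perp$. We denote by $\Lambda\ge1$ a large constant which depends only on the flow near $\supp\mu$ and bounds all the exponential rates below. For instance, $|X(\phi_tz)|\ge C^{-1}e^{-\Lambda t}$ for $t\ge0$, since $X$ is Lipschitz. Put
$$t_r=\frac{\log(1/r)}{200\Lambda}.$$

\begin{Lem}\label{linear}
Let $r$ be small, $y,y'\in\Sigma\cap B(z,3r)$, $\xi=\xi_y-\xi_{y'}$ and $0\le t\le t_r$. Then, uniformly in $z$,
\begin{align}
\phi_ty-\phi_ty'&=J_t\xi+O(e^{\Lambda t}r^2),\label{l1}\\
\dist(D\phi_t\xi,\R\hat X)&\le C|j_t\xi|+Ce^{\Lambda t}r^2,\label{l2}\\
|j_t\xi|&\ge C^{-1}e^{-\Lambda t}|y-y'|-Ce^{\Lambda t}r^2.\label{l3}
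\end{align}
\end{Lem}
\begin{proof}
The first two derivatives of $\phi_t$ grow at most exponentially, so \eqref{l1} is Taylor's formula. Write $J_t\xi=j_t\xi+\tau X(\phi_tz)$. Then $|\tau|/r$ grows at most exponentially in $t$, and
$$|\phi_ty-\phi_{t+\tau}y'|\le|j_t\xi|+O(e^{\Lambda t}r^2).$$
The distance between the lifts of these two points is $|D\phi_t\xi-\tau\hat X|+O(e^{\Lambda t}r^2)$. The graph property now gives \eqref{l2}. Finally, $y-y'$ is parallel to $\{g=0\}$, which is transverse to $X$. Hence $\dist(\xi,\R\hat X)\ge C^{-1}|y-y'|-Cr^2$. As $D\phi_t$ preserves $\hat X$, \eqref{l3} follows from \eqref{l2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonflat}]
Start from any section. For $|s|<s_0$, equip $\Sigma_s=\{\gamma_z(s):z\in\Sigma\}$ with the image of $\nu$. If some $\Sigma_s$ has no flat compact subset of positive measure, we replace $x_0$ by $\gamma_{x_0}(s)$ and $g$ by $g-s$, and we are done. Suppose that every $\Sigma_s$ has such a subset.

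\textbf{Step 1: flatness at all times.} There are uncountably many values of $s$. So we can find $\delta>0$, distinct $s_1,s_2,\dots$, and compact sets $F_i\subset\Sigma$ with $\nu(F_i)\ge\delta$, such that the image of $F_i$ in $\Sigma_{s_i}$ is flat. The points lying in infinitely many $F_i$ form a set of measure at least $\delta$.

Let $z$ be such a point, and let $\tau_i(z)$ be the time from $z$ to $\gamma_z(s_i)$. Define a linear map $\omega\mapsto W_\omega$ on $\bigwedge^2T_{\hat z}\cT$ by
$$W_{\xi\wedge\eta}(t)=J_t\xi\wedge J_t\eta\wedge X(\phi_tz).$$
Each $W_\omega$ is analytic in $t\in\R$. If it vanishes at $\tau_i(z)$ for all $i$ with $z\in F_i$, it vanishes identically. Since $\omega$ ranges over a finite-dimensional space, a finite set $I$ of these indices already has this property. Hence, for some $C$,
\begin{equation}\label{determine}
|W_\omega(t)|\le Ce^{\Lambda t/2}\max_{i\in I}|W_\omega(\tau_i(z))|\qquad\text{for all $\omega$ and all $t\ge0$.}
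\end{equation}
There are countably many choices of $I$ and of an integer $C$. So for one such choice, the compact set $G$ of points $z\in\bigcap_{i\in I}F_i$ satisfying \eqref{determine} has positive measure.

Let $z\in G$ and $y,y'\in G\cap B(z,3r)$. For $i\in I$, the vector $\gamma_y(s_i)-\gamma_z(s_i)$ equals $J_{\tau_i(z)}\xi_y$ up to a multiple of $X$ and an error $O(r^2)$. The same holds for $y'$. Flatness gives $W_{\xi_y\wedge\xi_{y'}}(\tau_i(z))=O(r^{9/4})$. By \eqref{determine} and the lower bound on $|X|$,
\begin{equation}\label{wedge}
|j_t\xi_y\wedge j_t\xi_{y'}|\le Ce^{\Lambda t}r^{9/4}\le r^{2.2}\qquad(0\le t\le t_r)
\end{equation}
when $r$ is small.

\textbf{Step 2: choice of three orbits.} Let $\chi$ be given by Lemma \ref{neighbors}. Choose $\theta>0$ with
$$7\theta<\min\Big\{\frac1{200},\frac{\chi}{400\Lambda}\Big\}.$$
Let $G'\subset G$ be a compact set of positive measure on which that lemma holds for $G$ with a common constant. Apply the lemma again, now to $G'$, at one point $z_1$ and with the radii $r$ and $r^{1+2\theta}$. For every small $r$ we obtain $z_2,z_3\in G'$ such that the mutual distances of $z_1,z_2,z_3$ lie in $[r^{1+4\theta},2r]$. The three orbits stay within $Cr$ of each other for all $t\ge0$.

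Let $z$ be a vertex of this triangle with the largest angle, and let $y',y''$ be the other two. Since $z\in G'$, it has an unstable neighbor $y\in G$ as in Lemma \ref{neighbors}, with
$$r^{1+7\theta}\le|y-z|\le r^{1+5\theta}.$$
We linearize at $z$ and put $\eta=\xi_y$. By \eqref{l3}, the images under $j_t$ of $0,\eta,\xi_{y'},\xi_{y''}$ are at mutual distances at least $r^{1.02}$ for $0\le t\le t_r$.

Together with \eqref{wedge}, this shows that any two of $j_0\eta,j_0\xi_{y'},j_0\xi_{y''}$ make an angle which is $o(1)$-close to $0$ or to $\pi$ as $r\to0$. Up to errors $O(r^2)$, these vectors are the images of $y-z$, $y'-z$, $y''-z$ under a linear isomorphism of bounded distortion. The angle of the triangle at $z$ is at least $\pi/3$. So $j_0\xi_{y'}$ and $j_0\xi_{y''}$ have almost opposite directions. One of them, say $j_0\xi$ with $\xi=\xi_{y'}$, has almost the direction of $j_0\eta$. It is also much longer than $j_0\eta$. Thus the continuous function
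$$b(t)=\langle j_t(\xi-\eta),j_t\eta\rangle$$
is positive at $t=0$.

\textbf{Step 3: the contradiction.} If $b(t)=0$ for some $t\le t_r$, then
$$|j_t\xi\wedge j_t\eta|=|j_t(\xi-\eta)|\,|j_t\eta|\ge r^{2.04},$$
contrary to \eqref{wedge}. So $b(t_r)>0$, which implies $|j_{t_r}\xi|>|j_{t_r}\eta|$. The orbits of $z$ and $y'$ stay within $Cr$, so \eqref{l1} gives $|j_{t_r}\xi|\le Cr$. On the other hand, \eqref{l2} and \eqref{unstable} give
$$|j_{t_r}\eta|\ge C^{-1}r^{1+7\theta-\chi/(200\Lambda)}-Cr^{1.99}.$$
This is much larger than $r$, by the choice of $\theta$.
\end{proof}

From now on, $\Sigma$ is a section as in Theorem \ref{nonflat}.

\section{Technical estimates on polynomials}\label{poly}
For a polynomial $P=\sum p_\alpha x^\alpha$ put $\|P\|=\sum|p_\alpha|$. This norm is submultiplicative, and $|P|\le\|P\|$ on the unit polydisc.

\subsection{Vanishing at many points}
Put $m_0=1$ and $m_{l+1}=\lceil5m_l/2\rceil$, so that $m_l\le2(5/2)^l$. Fix $\ell\ge1$, and let $\cP$ be the space of polynomials on $\R^D$ of degree at most $2m_\ell$. For a finite set $Z$, let $\Ev(Z)\subset\cP^*$ be the span of the evaluations at its points. Let $\Jet_x^m\subset\cP^*$ be the span of the derivatives of order less than $m$ at $x$. We say that $P$ \emph{vanishes to order $m$} at $x$ if it is annihilated by $\Jet^m_x$.

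The next lemma lets points collide, a device familiar from the interpolation theory of multiple points (compare \cite{AH95}).

\begin{Lem}\label{collision}
Let $F\subset\Sigma$ be compact with $\nu(F)>0$. There are $x\in F$ and sets $Z_n\subset F$ of $3^\ell$ points, converging to $\{x\}$, such that $\Ev(Z_n)$ has dimension $3^\ell$ and converges to a subspace of $\Jet_x^{m_\ell}$.
\end{Lem}
\begin{proof}
Put $F^0=F$. Let $F^{l+1}$ be the set of limits of fat triangles with vertices in $F^l$ and diameter tending to zero. It is a closed subset of $F^l$. Every compact subset of $F^l\setminus F^{l+1}$ is flat. By Theorem \ref{nonflat}, $\nu(F^l)=\nu(F)$ for all $l$, so $F^\ell\ne\emptyset$. We prove by induction on $l\le\ell$ that the conclusion, with $l$ in place of $\ell$, holds at every $x\in F^l$. For $l=0$ take $Z_n=\{x\}$.

Let $l<\ell$, $m=m_l$ and $m'=m_{l+1}$. Consider a fat triangle $\Delta\subset F^l$ of small diameter $r$. For each vertex $v$ there is an affine function $u_v$ which equals $1$ at $v$, vanishes at the other two vertices, and has $|\nabla u_v|\le r^{-5/4}$. Let $T_v$ denote the Taylor polynomial of degree $m-1$ at $v$. Given polynomials $P_v$, the polynomial
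\begin{equation}\label{hermite}
\sum_{v\in\Delta}u_v^m\,T_v(P_vu_v^{-m})
\end{equation}
has degree at most $2m-1$ and agrees with $P_v$ to order $m$ at each $v$. So the sum $S_\Delta=\sum_{v\in\Delta}\Jet_v^m$ is direct. Apply the induction hypothesis at the three vertices. We find sets $Z\subset F$ of $3^{l+1}$ points, tending to $\Delta$, for which $\Ev(Z)$ has dimension $3^{l+1}$ and tends to a subspace of $S_\Delta$.

Now let $\Delta$ shrink to $x\in F^{l+1}$. Let $P\in\cP$ vanish to order $m'$ at $x$. Let $P'$ be its translate by $v_0-x$, where $v_0$ is a vertex. Then $P'\to P$, and the derivatives of $P'$ of order $i<m$ at each vertex are $O(r^{m'-i})$. So the Taylor coefficients of $P'u_v^{-m}$ of order $i<m$ at $v$ are $O(r^{m'-5i/4})$. Let $P''$ be the polynomial \eqref{hermite} with all $P_v=P'$. Then
$$\|P''\|=O\big(r^{m'-5(2m-1)/4}\big)=O(r^{5/4}).$$
Thus $P'-P''$ is annihilated by $S_\Delta$ and tends to $P$. Hence every limit of the spaces $S_\Delta$ lies in $\Jet_x^{m'}$. A diagonal choice completes the induction.
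\end{proof}

Fix $0<R<1$ and write $m=m_\ell$. Call a set $Z$ of $3^\ell$ points a \emph{packet} if $\dim\Ev(Z)=3^\ell$ and there are $x\in\Sigma$ and $P_Z\in\cP$ with
$$Z\subset B(x,R),\qquad P_Z|_Z=0,\qquad \big\|P_Z-|\cdot-x|^{2m}\big\|<\tfrac12R^{2m}.$$
This is an open condition on the points of $Z$, because $\Ev(Z)$ is continuous where it has full dimension. By Lemma \ref{collision}, every compact set of positive $\nu$-measure contains a packet. For a packet we have
\begin{equation}\label{packet}
\|P_Z\|\le(5D)^m,\qquad |P_Z(y)|\ge\tfrac12R^{2m}\quad\text{if $y\in\Sigma$ and $\dist(y,Z)\ge2R$.}
\end{equation}

\begin{Lem}\label{partition}
Let $T_n\to\infty$. Let $Y_n$ be finite multisets in $\Sigma$ such that $T_n^{-1}\sum_{z\in Y_n}\delta_z$ converges weakly to a multiple of $\nu$. Then $Y_n$ splits into packets and a remainder of $o(T_n)$ points.
\end{Lem}
\begin{proof}
Remove packets from $Y_n$ as long as possible. Suppose that the remainder is not $o(T_n)$. Along a subsequence, its counting measure divided by $T_n$ converges to a measure $\nu'\neq0$ bounded by a multiple of $\nu$. Then $\nu(\supp\nu')>0$, so $\supp\nu'$ contains a packet. By openness, so does the remainder for some large $n$. This is a contradiction.
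\end{proof}

\subsection{Sampling on the section}
The following lemma turns sums over crossings into integrals of potentials. It uses the Gaussian regularization of the Shannon sampling kernel; compare \cite{Qi03}.

\begin{Lem}\label{kick}
There are $A_0,c_1>0$ with the following property. For every large integer $k$ and every $y\in\Sigma'$ there is a polynomial $\Psi$, with $\deg\Psi\le A_0k$ and $\|\Psi\|\le e^{A_0k}$, such that
$$\Big|\int_0^T(\Psi P)(\phi_tx)\,dt-\sum_zw_z(0)e^{-k|z-y|^2}P(z)\Big|\le Te^{-c_1k}\|P\|$$
for every polynomial $P$, whenever $T\ge1$ and $x,\phi_Tx\in K\setminus U$. The sum is over the crossings of the segment.
\end{Lem}
\begin{proof}
We first prove the estimate for the entire function
$$\Psi_0(x)=\exp\Big(-k\sum_i(x_i-y_i)^2\Big)\frac{\sin kg(x)}{\pi g(x)}.$$
On $K\setminus U$ we have $|\Psi_0|\le ke^{-kr_1^2}$. The strand through $z$ contributes
$$\int_{-s_0}^{s_0}f(s)\frac{\sin ks}{\pi s}\,ds,\qquad f(s)=e^{-kq(s)}P(\gamma_z(s))w_z(s),$$
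where $q(s)=\sum_i(\gamma_z(s)_i-y_i)^2$. Since $g(\gamma_z(s))=s$ and $g(y)=0$,
$$\operatorname{Re}q(s)=|\operatorname{Re}\gamma_z(s)-y|^2-|\operatorname{Im}\gamma_z(s)|^2\ge(\operatorname{Re}s)^2-C_1(\operatorname{Im}s)^2.$$
Put $b=\min\{s_0,1/(2C_1)\}$. Let $\Gamma^\pm$ be the polygonal path through $-s_0$, $-s_0\pm ib$, $s_0\pm ib$, $s_0$. By the residue theorem, the contribution of the strand equals
$$f(0)+\frac1{2\pi i}\int_{\Gamma^+}f(s)e^{iks}\frac{ds}s-\frac1{2\pi i}\int_{\Gamma^-}f(s)e^{-iks}\frac{ds}s .$$
On $\Gamma^\pm$ we have $|e^{-kq(s)\pm iks}|\le\exp(-k\min\{s_0^2,b/2\})$ and $|P(\gamma_z(s))|\le\|P\|$. Summing over the $O(T)$ strands gives the estimate for $\Psi_0$.

On the polydisc of radius $4$ we have $|\Psi_0|\le e^{Ck}$. So its Taylor coefficients at $0$ are at most $e^{Ck}4^{-|\alpha|}$. For large $A_0$, the truncation $\Psi$ at degree $A_0k$ has norm at most $e^{A_0k}$ and differs from $\Psi_0$ by at most $e^{-k}$ on $K$.
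\end{proof}

\section{Proof of the main results}\label{proofs}
\subsection{Exclusion of degenerate potentials}
We return to the family $(L_\sigma)$ and put $N=2d+p+1$. For a curve $\gamma:[0,T]\to\widetilde M$ and a potential $\psi$, let $\int_\gamma\psi$ be the time integral of $\psi$ along the corresponding curve in $Q$.

\begin{Def}\label{degenerate}
For positive integers $A,B,k$, let $\cD(A,B,k)$ be the set of analytic potentials $V$ for which there exist a parameter $\sigma\in[-A,A]^p$, an integer $T\in[2,k^2]$, minimizers $\gamma_0,\dots,\gamma_N:[0,T]\to\widetilde M$ of $L_\sigma-V$, and polynomials $\psi_1,\dots,\psi_N$, such that:
\begin{enumerate}
\item each $\gamma_j$ has speed at most $A$, and its initial and final points are within $e^{-Bk}$ of those of $\gamma_0$;
\item $\deg\psi_i\le Ak$ and $\|\psi_i\|\le e^{Ak}$;
\item $\big|\int_{\gamma_j}\psi_i-\int_{\gamma_0}\psi_i-\delta_{ij}\big|\le\frac1{2N}$ for $1\le i,j\le N$.
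\end{enumerate}
\end{Def}

After a deck transformation, $\gamma_0(0)$ lies in a fixed compact set. The $\gamma_j$ solve the Euler--Lagrange equation with bounded speed, so they are compact in $C^1$ when $V$ stays bounded in $C^1$. Limits of minimizers are minimizers. Hence $\cD(A,B,k)$ is closed, for the $C^1$ topology, in the set of analytic potentials.

The next proof uses the concavity of the minimal action in the potential, as in \cite{Mane96,BC08}. It discretizes a continuum of auxiliary data and discards a small set of coefficients for each cell. That counting scheme is used for barrier functions in \cite{CY04,CC17}.

\begin{Pro}\label{exclusion}
For all $A$ and $\rho\in(0,1)$ there is $B=B(A,\rho)$ such that, for every analytic $V_*$ and all large $k$,
$$\bP\{a:V_*+V_a\in\cD(A,B,k)\}\le e^{-k}.$$
\end{Pro}
\begin{proof}
Put $\vep=e^{-Bk}$, $e_\alpha=\rho^{|\alpha|}x^\alpha$, $A'=A(1+\log(1/\rho))$ and $r=e^{-(NA'+1)k}$. The constants below do not depend on $k$ or $a$. Note that the $V_a$ are bounded in $C^1$. For a set $S$ of $N$ multi-indices, put $m_S(\gamma)=(\int_\gamma e_\alpha)_{\alpha\in S}\in[-T,T]^S$.

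\textbf{Step 1: a simplex of moments.} Suppose $V_*+V_a\in\cD(A,B,k)$. Write $\psi_i=\sum_{|\alpha|\le Ak}c_{i\alpha}e_\alpha$, so that $\sum_\alpha|c_{i\alpha}|\le e^{A'k}$. The absolute values of the $N\times N$ minors of $(c_{i\alpha})$ add up to at most $e^{NA'k}$. By (3), the matrix $(\int_{\gamma_j}\psi_i-\int_{\gamma_0}\psi_i)$ has determinant at least $2^{-N}$.

The Cauchy--Binet formula now gives a set $S\subset\{|\alpha|\le Ak\}$ for which the simplex with vertices $m_S(\gamma_0),\dots,m_S(\gamma_N)$ has volume at least $C^{-1}e^{-NA'k}$. Its facets have area $O(T^{N-1})$, and $T\le k^2$. So it contains a ball of radius $r$ when $k$ is large.

Record the following data: $T$, the set $S$, a closed cell of diameter at most $\vep$ containing $(\sigma,\gamma_0(0),\gamma_0(T))$, and a closed cell of diameter at most $r$ containing the center of the ball. Since $\widetilde M$ has polynomial growth, at most $k^C\vep^{-(2d+p)}r^{-N}$ sets of data are needed.

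\textbf{Step 2: fixed data.} Fix the data and all $a_\alpha$ with $\alpha\notin S$. Suppose that two values $u,u'\in[-1,1]^S$ of the remaining coefficients realize the data, with parameters $\sigma,\sigma'$ and minimizers $\gamma_i,\gamma_j'$. Let $\mathbb A_u$ be the action for the parameter $\sigma$ and the coefficients $u$.

The endpoints of $\gamma_i$ and $\gamma_j'$ are $O(\vep)$-close. Either curve can be given the endpoints of the other by a modification on $[0,1]\cup[T-1,T]$ which changes the action by $O(\vep)$. Replacing $\sigma'$ by $\sigma$ changes it by $O(T\vep)$. Minimality gives
$$\mathbb A_u(\gamma_i)\le\mathbb A_u(\gamma_j')+CT\vep,\qquad \mathbb A_{u'}(\gamma'_j)\le\mathbb A_{u'}(\gamma_i)+CT\vep .$$
Since $\mathbb A_u-\mathbb A_{u'}=\langle u'-u,m_S\rangle$, adding these inequalities yields
$$\langle u'-u,\,m_S(\gamma_i)-m_S(\gamma_j')\rangle\le2CT\vep\qquad\text{for all } i,j.$$
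The convex hull of the vectors $m_S(\gamma_i)-m_S(\gamma'_j)$ is the difference of the two simplices. It contains the ball of radius $r$ about $0$. Hence $|u-u'|\le2CT\vep/r$. By Fubini's theorem, given data are realized with probability at most $(CT\vep/r)^N$.

The total probability is therefore at most $k^C\vep r^{-2N}$. It suffices to take $B\ge2N(NA'+1)+2$.
\end{proof}

\subsection{Choice of a crossing}
Let $\mu$, $h$, $K$ and $\Sigma$ be as in Sections \ref{prelim}--\ref{poly}. In the autonomous case put $\mu_0=\mu$. In the periodic case let $\mu_0$ be the probability measure induced by $\mu$ on the time-zero slice. In both cases $\mu_0$ is $\phi_1$-invariant. It has no atoms, by Theorem \ref{facts}(1). We take $r_0,s_0$ so small that $\mu_0(U)\le1/8$.

Let $Y$ be a finite multiset in $\Sigma$, and let $T\ge n_0\ge2$ be integers. Call $y\in\Sigma$ \emph{crowded at level $i$} if $B(y,e^{-i})$ contains more than $T/i^3$ points of $Y$. Call it \emph{crowded} if this holds for some integer $i\ge n_0$. It then holds for some $i\in[n_0,T]$. If $y$ is not crowded, then $y\notin Y$ and
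\begin{equation}\label{near}
\sum_{z\in Y\cap B(y,e^{-n_0})}\log\frac1{|y-z|}\le\sum_{i\ge n_0}(i+1)\frac T{i^3}\le\frac{3T}{n_0}.
\end{equation}

\begin{Lem}\label{crowded}
There is a Borel set $\Omega\subset K$ with $\mu_0(\Omega)\ge3/4$ such that:
\begin{enumerate}
\item the counting measure of the crossings of $\phi_{[0,T]}x$, divided by $T$, converges weakly to $\nu$ as $T\to\infty$, uniformly in $x\in\Omega$;
\item given $C_0$, if $n_0$ is large and then $T$ is large, every $Y$ with $\#Y\le C_0T$ satisfies
$$\mu_0\{x\in\Omega:\text{all points of }\phi_{[0,T]}x\cap\Sigma'\text{ are crowded}\}\le e^{-hT/2}.$$
\end{enumerate}
\end{Lem}
\begin{proof}
By Theorem \ref{facts}(1), there is $\delta_0>0$ such that, on a set of measure greater than $7/8$, uniformly for large $T$,
\begin{equation}\label{bowen}
\mu_0\{x':|\phi_nx'-\phi_nx|<\delta_0\text{ for }0\le n<T\}\le e^{-3hT/4}.
\end{equation}
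Let $\cA$ be a finite partition of $K$ into sets of diameter less than $\delta_0$. Choose $\delta>0$ with $2\delta\log(2\#\cA)\le h/10$. By ergodicity there is an integer $n_1$ such that the points which do not reach $\Sigma'$ at a time in $(0,n_1-1]$ have $\mu$-measure less than $\delta/2$. The theorems of Birkhoff and Egorov now give a set $\Omega$ on which (1) and \eqref{bowen} hold, together with the following property. For large $T$, at most $\delta T$ integers $n\in[0,T)$ are followed by no visit to $\Sigma'$ during $(n,n+n_1]$.

We prove (2) by coding the orbits in question. A $2e^{-i}$-separated set of points crowded at level $i$ has at most $C_0i^3$ elements. So these points are covered by $C_0i^3$ balls of radius $2e^{-i}$. Put $l_i=\lfloor i/(2\Lambda)\rfloor$.

Scan the integers $n=0,\dots,T-1$, skipping those which already lie in a block. Suppose the segment visits $\Sigma'$ at a time $t\in(n-1,n]$, at a point crowded at level $i\in[n_0,T]$. Then we open the block $[n,n+l_i)$ and write a symbol of level $i$. The symbol records $i$, one of the above balls containing the point, and $n-t$ up to an error $\delta_0/(4\max|X|)$. There are $O(i^3)$ symbols of level $i$. If there is no such visit, we call $n$ \emph{free} and write the element of $\cA$ containing $\phi_nx$.

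Two orbits with the same code are, throughout a block of level $i$, at distance at most $Ce^{\Lambda l_i-i}+\delta_0/2$. This is less than $\delta_0$ for large $n_0$. By \eqref{bowen}, the points of $\Omega$ with a given code have measure at most $e^{-3hT/4}$.

If a free $n<T-n_1$ is followed by a visit during $(n,n+n_1]$, then a block opens within $n_1$ steps. There are at most $T/l_{n_0}+1$ blocks. So the number of free integers is at most
$$\delta T+n_1(T/l_{n_0}+2)\le2\delta T.$$
Give each element of $\cA$ the weight $1/(2\#\cA)$, and each symbol of level $i$ the weight $i^{-6}$. For large $n_0$ the weights add up to at most $1$, and $6\log i\le hl_i/20$ for all $i\ge n_0$. The blocks have total length at most $2T$. So the product of the weights in any code is at least $e^{-hT/10}e^{-hT/10}$.

No code is a proper prefix of another. Hence these products add up to at most $1$, and there are at most $e^{hT/5}$ codes. This proves (2).
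\end{proof}

\subsection{Positive entropy forces degeneracy}
\begin{Pro}\label{forces}
Let $V$ be analytic. Suppose that some $L_\sigma-V$ has an ergodic $c$-minimal measure of entropy $h>0$. Then there is $A$ such that, for every $B$, we have $V\in\cD(A,B,k)$ for all large $k$.
\end{Pro}
\begin{proof}
Use the section chosen above. Take an integer $A\ge A_0+3$ which also bounds $|\sigma|$ and the speeds on $\supp\mu$. Given $B$, put
$$T=\lceil 4(2dB+1)k/h\rceil,\qquad \kappa=\min\{1,c_1/4\}.$$
We shall choose a large $n_0$, then a large $\ell$, and finally let $k\to\infty$.

\textbf{Step 1: the minimizers.} The points $x\in\Omega$ with $x,\phi_Tx\notin U$ have $\mu_0$-measure at least $1/2$. Lift their orbit segments to $\widetilde M$, starting in a fixed bounded fundamental domain. These lifts are minimizers. The pairs of endpoints can be divided into at most $T^Ce^{2dBk}\le\frac12e^{hT/4}$ cells of diameter at most $e^{-Bk}$. So the set $\Omega_1$ of points corresponding to one of the cells has $\mu_0(\Omega_1)\ge e^{-hT/4}$.

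Choose $N+1$ points independently, according to $\mu_0$ conditioned on $\Omega_1$. Let $\gamma_0,\dots,\gamma_N$ be their minimizers. For $1\le j\le N$, let $Y_j$ be the multiset of crossings of the $N$ curves other than $\gamma_j$. Then $\#Y_j\le C_0T$, where $C_0$ depends only on $N$ and the section. Moreover $Y_j$ is independent of $\gamma_j$. By Lemma \ref{crowded}(2), with probability at least $1-Ne^{-hT/4}$, every $\gamma_j$ with $j\ge1$ has a crossing $y_j\in\Sigma'$ which is not crowded for $Y_j$. Fix such a choice for each large $k$.

\textbf{Step 2: polynomials of small degree.} Fix $j\ge1$ and put $R=e^{-n_0}/4$. By Lemmas \ref{crowded}(1) and \ref{partition}, $Y_j$ splits into packets and $o(T)$ single points. Break into single points every packet which meets $B(y_j,2R)$. Such packets lie in $B(y_j,e^{-n_0})$, so this adds at most $T/n_0^3$ single points. Put
$$\widetilde P_j(x)=\prod_{\text{packets }Z}P_Z(x)\prod_{\text{single points }z}|x-z|^2 .$$
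This polynomial vanishes on $Y_j$. There are at most $C_0T/3^\ell$ packets, and we estimate their factors by \eqref{packet}. Each remaining factor has norm at most $4D$. Its value at $y_j$ is controlled by \eqref{near} if $|z-y_j|<e^{-n_0}$, and is at least $e^{-2n_0}$ otherwise. We obtain
$$\deg\widetilde P_j+\log\frac{\|\widetilde P_j\|}{|\widetilde P_j(y_j)|}\le C\Big(\frac{n_0m_\ell}{3^\ell}+\frac1{n_0}\Big)T+o(T),$$
where $C$ does not depend on $n_0$ or $\ell$. The ratio $T/k$ is bounded, and $m_\ell/3^\ell\to0$. So we can choose $n_0$ and then $\ell$ such that the right side is at most $\kappa k$ for large $k$. Then $P_j=\widetilde P_j/\widetilde P_j(y_j)$ satisfies
$$P_j|_{Y_j}=0,\qquad P_j(y_j)=1,\qquad\deg P_j\le\kappa k,\qquad\|P_j\|\le e^{\kappa k}.$$

\textbf{Step 3: the test potentials.} Let $\Psi_j$ be given by Lemma \ref{kick} for $y=y_j$. Apply that lemma with $P=P_j^2$. The error is at most $Te^{-c_1k/2}=o(1)$. For $i\ne j$ the sum over the crossings of $\gamma_i$ vanishes. For $\gamma_j$ all its terms are nonnegative, and one of them is $w_{y_j}(0)$. Hence
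$$\int_{\gamma_i}\Psi_jP_j^2=o(1)\quad(i\ne j),\qquad I_j:=\int_{\gamma_j}\Psi_jP_j^2\ge C^{-1}.$$
The polynomial $\psi_j=\Psi_jP_j^2/I_j$ has degree at most $(A_0+2)k$ and norm at most $e^{(A_0+3)k}$. All conditions of Definition \ref{degenerate} hold for large $k$.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{main2}}
\begin{proof}
Fix $\rho\in(0,1)$. Let $\cG_\rho$ be the set of analytic potentials $V$ such that, for every $A$, there are infinitely many $k$ with $V\notin\cD(A,B(A,\rho),k)$.

\textbf{Zero entropy.} Suppose that a Ma\~n\'e set of $L_\sigma-V$ has positive topological entropy. By the variational principle it carries an ergodic measure of positive entropy. This measure is $c$-minimal by Proposition \ref{mather}(1). Proposition \ref{forces} then shows that $V\notin\cG_\rho$.

\textbf{Full measure.} By Proposition \ref{exclusion} and the Borel--Cantelli lemma, $V_*+V_a\in\cG_\rho$ for almost every $a$. This proves Theorem \ref{main2}.

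\textbf{Genericity.} Let $E$ be admissible. Take $\rho<1/C_E$ and $\cG=\cG_\rho\cap E$. The sets $\cD(A,B,k)\cap E$ are closed, so $\cG$ is a $G_\delta$. The series \eqref{series} converges in $E$, uniformly in $a$. Thus the law of $V_a$ has compact support in $E$, and this support contains $0$. For every $V_*\in E$ this law gives full measure to $\cG-V_*$. So $\cG$ is prevalent and dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Let $L_0$ be the Legendre transform of $H_0$, and put $L_\sigma=e^\sigma L_0$. Completeness holds because the momentum grows at most linearly in time. The Lagrangian $L_\sigma-V$ is a constant multiple of $L_0-e^{-\sigma}V$. So they have the same flow and the same family of Ma\~n\'e sets, and Theorem \ref{main} applies.

(2) Apply Theorem \ref{main} to $\frac12|v|_{\mathbf g}^2$, and put $L=\frac12|v|_{\mathbf g}^2-V$. The action of $L+1$ along a curve is at least its length for the metric $2(1-V)\mathbf g$. Equality holds when the curve has energy $1$. So the geodesics in question, parametrized with energy $1$, are minimizers of $L$. By Proposition \ref{mather}(3), every ergodic measure on this compact set of orbits is $c$-minimal for some $c$. It is carried by $\Mane(c)$, and hence has zero entropy. By Abramov's formula, zero entropy is preserved by the change of time. The variational principle finishes the proof.
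\end{proof}

\appendix
\section{Nonuniformly hyperbolic theory}\label{app}
Let $\mu$ be as in Section \ref{prelim}, and let $\mu_0$ be as in Section \ref{proofs}. After cutting off the vector field far from $\supp\mu$, we may regard $\phi_t$ as a smooth flow on a closed manifold. For all but countably many $t$, the map $\phi_t$ is ergodic for $\mu$. So the following results on diffeomorphisms apply. Zero Lyapunov exponents are allowed in all of them.

\begin{The}\label{facts}
\begin{enumerate}
\item \textup{(Brin--Katok \cite{BK83})} For $\mu_0$-almost every $x$,
$$\lim_{\delta\to0}\liminf_{T\to\infty}-\frac1T\log\mu_0\{x':|\phi_nx'-\phi_nx|<\delta\text{ for }0\le n<T\}=h.$$
\item \textup{(Oseledets, Pesin; see \cite{BP07})} Through $\mu$-almost every $\zeta$ pass smooth stable and unstable manifolds $W^s(\zeta)$ and $W^u(\zeta)$. They are tangent to the sums $E^s,E^u$ of the Oseledets spaces with negative and with positive exponents. Neither space contains $\hat X$. The maps $\phi_t$, $t\ge0$, are uniformly Lipschitz on a neighborhood of $\zeta$ in $W^s(\zeta)$. There is $\chi>0$, independent of $\zeta$, such that
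$$\dist(D\phi_t\xi,\R\hat X)\ge C(\zeta)^{-1}e^{\chi t}|\xi|\qquad(\xi\in E^u,\ t\ge0).$$
\item \textup{(Ledrappier--Young \cite{LY85})} Let $\mu^u_\zeta$ be the conditional measures of a measurable partition subordinate to $W^u$, and let $B^u$ denote balls in $W^u$. There is a constant $\delta^u$, positive because $h>0$, such that $\mu^u_\zeta(B^u(\zeta,r))=r^{\delta^u+o(1)}$ as $r\to0$, for almost every $\zeta$. The same holds for $W^s$.
\end{enumerate}
\end{The}

In the autonomous case $\phi_1$ need not be ergodic. The limit in (1) is nevertheless constant, since it is invariant under the flow.

We use (2) and (3) in the following form, with the notation of Section \ref{geom}. Here $\Sigma$ is any section.

\begin{Lem}\label{neighbors}
Let $G\subset\Sigma$ be compact and $\theta>0$. For $\nu$-almost every $z\in G$ there is $C$ with the following property. For every $r\le1/C$ there are $y^s,y^u\in G$, whose distances from $z$ lie in $[r^{1+\theta},r]$, such that for all $t\ge0$,
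\begin{gather}
|\phi_ty^s-\phi_tz|\le Cr,\notag\\
\dist(D\phi_t\xi_{y^u},\R\hat X)\ge C^{-1}e^{\chi t}|y^u-z|-Ce^{\Lambda t}r^2.\label{unstable}
\end{gather}
For a fixed large $C$, the set of such $z$ is closed.
\end{Lem}
\begin{proof}
Let $\hat G\subset\supp\mu$ be the lift of the union of the strands through $G$. By Theorem \ref{facts}(3) and the Besicovitch density theorem on the leaves,
$$\mu^u_\zeta(\hat G\cap B^u(\zeta,r))=r^{\delta^u+o(1)}$$
for almost every $\zeta\in\hat G$. So for small $r$, the set $\hat G\cap W^u(\zeta)$ has a point whose leafwise distance from $\zeta$ lies in $[r^{1+2\theta/3},r^{1+\theta/3}]$.

By Fubini's theorem, for almost every $z\in G$ this holds at some point $\zeta$ above the strand of $z$. Flow $\zeta$ back to $\hat z$. We get a point $\phi_\tau\hat y\in W^u(\hat z)$ with $y\in G$. Its distance $\delta$ from $\hat z$ lies in the same range, up to constant factors. Transversality of the section gives $\tau=O(\delta)$. Thus
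$$\xi_y=\xi^u-\tau\hat X+O(\delta^2),$$
where $\xi^u\in E^u$ has norm comparable to $\delta$. Since $\hat X\notin E^u$, the norm $|\xi_y|$ is comparable to $\delta$. By the graph property, so is $|y-z|$. Hence $|y-z|\in[r^{1+\theta},r]$ for small $r$, and Theorem \ref{facts}(2) gives \eqref{unstable} for $y^u=y$.

The same argument on stable leaves gives $y^s$. Its orbit differs by a time shift $O(r)$ from an orbit in the local stable manifold of $\hat z$. This proves the first inequality. The last assertion follows from the compactness of $G$.
\end{proof}

\end{document}
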